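\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\HH}{\mathbf{H}}
\DeclareMathOperator{\ad}{ad}

\title{Bounded twin-width is not transducible\\ from bounded stack number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The iterated $2$-lifts of $K_4$ are cubic graphs of twin-width at most $6$. We prove that they cannot be transduced from any class of bounded stack number, even if the transduction may use the vertex order of the layout. The obstruction is a new parameter, called alternation depth, and it is the only one: a weakly sparse class is transducible from $3$-stack graphs if and only if its alternation depth is bounded. We deduce that the ordered graphs avoiding a permutation $\sigma$ transduce all classes of bounded twin-width exactly when $\sigma$ is not separable. We also show that a permutation class can be sorted by a bounded number of stacks in series exactly when it omits a separable permutation.
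\end{abstract}

\section{Introduction}

A \emph{first-order transduction} colors the vertices of a graph, redefines adjacency by a fixed first-order formula, and deletes some vertices. A class $\D$ is \emph{transducible} from a class $\C$ if a single transduction produces all graphs of $\D$ from graphs of $\C$. Several central properties of graph classes, such as bounded clique-width and bounded twin-width, are inherited in this way. They are called \emph{transduction ideals}; see the survey~\cite{survey}.

It is much harder to separate two classes that lie in the same known ideals. Gajarsk\'y, Pilipczuk and Pokr\'yvka~\cite{GPP} proposed such problems as a route to new ideals. They showed that 3D-grids are not transducible from planar graphs, as did Hlin\v{e}n\'y and Jedelsk\'y~\cite{HJ}. Later separations use weak coloring numbers~\cite{GGJPT} and drawings with restricted crossings~\cite{HJ2}.

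We study a far richer source, the graphs of bounded \emph{stack number}, also known as book thickness. By the subdivision theorems of Dujmovi\'c and Wood~\cite{DW}, the $3$-stack graphs transduce every class of bounded stack number or bounded queue number. This includes planar graphs, all proper minor-closed classes~\cite{queue}, and grids of every fixed dimension. If the formula may use the vertex order of the layout, then one also obtains tree orders, and hence all classes of bounded clique-width~\cite{Colcombet}. Everything obtained in this way has bounded twin-width~\cite{tww1,tww2}. Is this all of bounded twin-width?

There are reasons to think it might be. Some single class does transduce all classes of bounded twin-width~\cite{BBGT}. Counting gives no obstruction, since classes of bounded twin-width are small~\cite{tww2}. Expansion gives none either, since there are $3$-stack expanders~\cite{DSW}. The sparse classes of bounded twin-width and unbounded stack number in~\cite{DEHMW,EHMNSW} have bounded queue number, so they too are transducible from $3$-stack graphs.

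\paragraph{Our results.}
The answer is negative, already for cubic graphs. Let $\LL$ be the class of graphs obtained from $K_4$ by repeatedly taking $2$-lifts. These graphs have twin-width at most $6$~\cite{tww2}.

An ordered graph \emph{contains} a permutation $\sigma$ of $[n]$ if it has vertices $u_1<\dots<u_n<v_1<\dots<v_n$ such that $u_iv_{\sigma(i)}$ is an edge for every $i$. Otherwise it \emph{avoids} $\sigma$. Let $\OO_\sigma$ be the class of ordered graphs avoiding $\sigma$. Layouts with boundedly many stacks avoid an increasing permutation, and layouts with boundedly many queues avoid a decreasing one. Both permutations are \emph{separable}, that is, built from one-element permutations by direct and skew sums.

\begin{theorem}\label{thm:main}
The class $\LL$ is not transducible from any class of bounded stack number. More generally, it is not transducible from $\OO_\sigma$ for any separable permutation $\sigma$.
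\end{theorem}

A weak consequence is that $\LL$ has unbounded queue number; a separation of twin-width from queue number was asked for in~\cite{tww7}. The assumption on $\sigma$ in Theorem~\ref{thm:main} is the exact one.

\begin{corollary}\label{cor:dichotomy}
The class $\OO_\sigma$ transduces every graph class of bounded twin-width if and only if $\sigma$ is not separable.
\end{corollary}

Our tool is a parameter that we call \emph{alternation depth}. A class has bounded alternation depth if its graphs can be ordered so as to avoid one fixed separable permutation. We show that this describes exactly which sparse classes can be obtained from stack layouts. A class is \emph{weakly sparse} if it excludes some $K_{t,t}$ as a subgraph.

\begin{theorem}\label{thm:char}
For a weakly sparse graph class $\D$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\D$ has bounded alternation depth.
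\item For some $k$, every graph in $\D$ has a $3$-stack subdivision with at most $k$ new vertices on each edge.
\item $\D$ is transducible from the class of $3$-stack graphs.
\item $\D$ is transducible from $\OO_\sigma$ for some separable $\sigma$.
\end{enumerate}
\end{theorem}

Blankenship and Oporowski conjectured that (ii) forces bounded stack number, and this was disproved in~\cite{DEHMW}. Theorem~\ref{thm:char} says what (ii) does force. Its proof passes through a result on sorting by stacks in series, a model that goes back to Knuth and Tarjan~\cite{Knuth,Tarjan}.

\begin{theorem}\label{thm:sorting}
A set of permutations can be sorted by a bounded number of stacks in series if and only if all its members avoid one fixed separable permutation.
\end{theorem}

The closest earlier result is the theorem of Bonnet, Bourneuf, Geniet and Thomass\'e~\cite{BBGT} that the permutations avoiding any fixed pattern are bounded products of separable permutations. Theorem~\ref{thm:sorting} determines when the factors can be taken to be single passes through a stack. Theorem~\ref{thm:main} shows that the obstruction survives in graphs, where the vertex order can be chosen freely.

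\subsection{Outline of the proof}

\begin{enumerate}
\item Composing two permutations increases alternation depth by at most a constant factor. Together with Gaifman's theorem, this shows that bounded alternation depth passes to weakly sparse transductions (Section~\ref{sec:depth}).
\item Permutations of bounded alternation depth are bounded products of stack passes. This gives Theorems~\ref{thm:char} and~\ref{thm:sorting}, and is not needed for Theorem~\ref{thm:main} (Section~\ref{sec:stacks}).
\item There are $d^{O(1)}$ automorphisms of a binary tree whose union has alternation depth at least $d$ under \emph{every} ordering of the leaves (Section~\ref{sec:trees}).
\item These automorphisms can be realized by walks of length $O(\log d)$ in a graph of $\LL$. By the first step, this graph has large alternation depth (Section~\ref{sec:finish}).
\end{enumerate}

\section{Preliminaries}

We write $[m,n]=\{m,\dots,n\}$ and $[n]=[1,n]$. Logarithms are binary, $\HH$ is Shannon entropy, and $d_{TV}$ is total variation distance. We use the basic properties of entropy and Pinsker's inequality, in the weak form $d_{TV}(\mu,\nu)\le\sqrt{D(\mu\|\nu)}$; see~\cite{CT}. We also use McDiarmid's inequality~\cite{McD}: if a function of $n$ independent variables changes by at most $c$ when one variable changes, then it deviates from its mean by more than $\delta$ with probability at most $2\exp(-2\delta^2/(nc^2))$.

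\subsection{Logic}

Graphs are structures over $\{E\}$, and ordered graphs are structures over $\{E,<\}$. A \emph{transduction} $\T$ consists of finitely many unary predicates and a symmetric, irreflexive formula $\psi(x,y)$. The set $\T(G)$ consists of the induced subgraphs of the graphs defined by $\psi$ in all expansions of $G$ by these predicates. If $G$ is ordered, then $\psi$ may use the order. Transductions producing other binary structures are defined in the same way, and transductions compose.

Some authors also allow a bounded number of copies of each vertex. For $\OO_\sigma$ this changes nothing, as copies can be simulated by isolated vertices inserted right after each vertex.

We use the following standard consequence of Gaifman's locality theorem.

\begin{theorem}[\cite{Gaifman}]\label{thm:gaifman}
For every $q$ there is $r$ with the following property. For every formula $\psi(x,y)$ of quantifier rank at most $q$, over any finite relational signature, there is $N$ such that every structure has a coloring with $N$ colors in which, for $u,v$ at distance more than $r$ in the Gaifman graph, the truth of $\psi(u,v)$ depends only on the colors of $u$ and $v$.
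\end{theorem}

\subsection{Graph theory}

Graphs are finite and simple. In an ordered graph, edges $uv$ and $u'v'$ \emph{cross} if $u<u'<v<v'$ and \emph{nest} if $u<u'<v'<v$. An \emph{$s$-stack layout} is a vertex order together with a partition of the edges into $s$ sets, none containing two crossing edges. Queue layouts forbid nesting instead. The stack number and the queue number are the least possible numbers of sets.

\begin{theorem}[\cite{DW}]\label{thm:DW}
Every $s$-stack graph has a $3$-stack subdivision with $O(\log s)$ new vertices on each edge.
\end{theorem}

A \emph{$2$-lift} of $G$ replaces every vertex by two vertices and every edge by a perfect matching between the corresponding pairs. Marcus, Spielman and Srivastava~\cite{MSS} proved that every cubic graph has a $2$-lift whose new eigenvalues are at most $2\sqrt2$. Iterating from $K_4$ gives a family of expanders, and hence the following.

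\begin{theorem}[\cite{MSS}]\label{thm:MSS}
For every power of two $n\ge4$, the class $\LL$ contains a connected $n$-vertex graph of diameter $O(\log n)$.
\end{theorem}

\subsection{Permutations}

A \emph{relation} is a set $R\subseteq X\times Y$ of \emph{points}, where $X$ and $Y$ are finite linearly ordered sets. It \emph{contains} a permutation $\sigma$ of $[n]$ if there are $x_1<\dots<x_n$ and $y_1<\dots<y_n$ with $(x_i,y_{\sigma(i)})\in R$ for all $i$. Permutations and partial injections are treated as relations. Two linear orders on one finite set determine a permutation, written $(<_1,<_2)$.

Two sets of points are in \emph{increasing position} if one lies strictly to the right of and strictly above the other. They are in \emph{decreasing position} if one lies strictly to the right of and strictly below the other. Placing $\beta$ to the right of $\alpha$ in these two ways gives the \emph{direct sum} $\alpha\oplus\beta$ and the \emph{skew sum} $\alpha\ominus\beta$. We write $\alpha[\beta]$ for the result of replacing each point of $\alpha$ by a small copy of $\beta$. It is separable if $\alpha$ and $\beta$ are.

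\begin{theorem}[Marcus and Tardos~\cite{MT}]\label{thm:MT}
For every permutation $\sigma$ there is $c$ such that every relation $R\subseteq[n]^2$ avoiding $\sigma$ has at most $cn$ points.
\end{theorem}

\section{Alternation depth}\label{sec:depth}

Let $\sigma_0$ be the one-element permutation, and let
\[
\sigma_{d+1}=\begin{cases}\sigma_d\oplus\sigma_d&\text{if $d$ is even,}\\ \sigma_d\ominus\sigma_d&\text{if $d$ is odd.}\end{cases}
\]
Each $\sigma_d$ is separable and equal to its inverse. Every separable permutation is contained in some $\sigma_d$.

\begin{definition}
The \emph{alternation depth} $\ad(R)$ of a relation $R$, or \emph{depth} for short, is the largest $d$ such that $R$ contains $\sigma_d$; we set $\ad(\emptyset)=-1$. The depth of an ordered graph is the depth of its adjacency relation. The depth of a graph is the minimum over all its vertex orders.
\end{definition}

The following observation is immediate from the definition.
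\begin{quote}
$(*)$ Let $A,B\subseteq R$ with $\ad(A)=\ad(B)=\ad(R)=d\ge0$. If $d$ is even, then $A$ and $B$ are not in increasing position. If $d$ is odd, then they are not in decreasing position.
\end{quote}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:closure}
Every weakly sparse class transducible from a class of ordered graphs of bounded depth has bounded depth.
\end{theorem}

First we check that the definition agrees with the one in the introduction. An ordered graph of depth less than $d$ clearly avoids $\sigma_d$. The converse holds up to a constant.

\begin{lemma}\label{lem:separated}
An ordered graph avoiding $\sigma_d$ has depth at most $d+1$.
\end{lemma}
\begin{proof}
Otherwise its adjacency relation contains $\sigma_d\ominus\sigma_d$. Let the two copies of $\sigma_d$ lie on $A_1\times B_1$ and $A_2\times B_2$, where $A_1<A_2$ and $B_2<B_1$. If $A_1<B_1$, the graph contains $\sigma_d$. If not, then $\max B_2<\min B_1\le\max A_1<\min A_2$, so the graph contains $\sigma_d^{-1}=\sigma_d$.
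\end{proof}

\subsection{Products and unions}

\begin{lemma}\label{lem:three}
Let $<_1,<_2,<_3$ be linear orders on a set $Z$ with $(<_1,<_3)=\sigma_{2n}$. Let $\emptyset\ne A\subseteq Z$, and let $a$ and $b$ be the depths of $(<_1,<_2)$ and $(<_2,<_3)$ restricted to $A$. Then $|A|\le3^n4^{a+b}$.
\end{lemma}
\begin{proof}
We use induction on $n$; the case $n=0$ is trivial. Call a subset of $A$ \emph{full} if its two depths are also $a$ and $b$. Suppose that two full sets are separated in each of the three orders, meaning that one entirely precedes the other. By $(*)$, the orders $<_1$ and $<_2$ agree on which set comes first exactly when $a$ is odd. Likewise, $<_2$ and $<_3$ agree exactly when $b$ is odd. So $<_1$ and $<_3$ agree exactly when $a\equiv b\pmod 2$.

We have $\sigma_{2n}=(\sigma_{2n-2}\oplus\sigma_{2n-2})\ominus(\sigma_{2n-2}\oplus\sigma_{2n-2})$. Let $A_1,\dots,A_4$ be the intersections of $A$ with these four quarters, and put $M=3^{n-1}4^{a+b}$. By induction $|A_i|\le M$, and every subset of $A_i$ that is not full has size at most $M/4$. Pair the indices as $\{1,3\},\{2,4\}$ if $a\equiv b\pmod2$, and as $\{1,2\},\{3,4\}$ otherwise.

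Consider a pair $\{i,j\}$ with $A_i,A_j\neq\emptyset$. Comparing their medians in $<_2$, we find subsets of $A_i$ and $A_j$, each of at least half the size, that are separated in $<_2$. By the choice of the pairing, these subsets are not both full. Hence $\min(|A_i|,|A_j|)\le M/2$. So each pair contributes at most $3M/2$ elements, and $|A|\le3M$.
\end{proof}

\begin{corollary}\label{cor:product}
Let $d\ge0$ and $r,k\ge1$.
\begin{enumerate}[(i)]
\item A composition of $r$ partial injections of depth at most $d$ has depth at most $20r^5(d+1)$.
\item A union of $k$ relations of depth at most $d$ has depth at most $10d+11+5\log k$.
\end{enumerate}
\end{corollary}
\begin{proof}
Note that $4<(4/3)^5$. Suppose that a composition of two partial injections of depth at most $d$ contains $\sigma_{2n}$. The initial, intermediate and final values give three orders on this copy. Lemma~\ref{lem:three} yields $4^n\le3^n4^{2d}$, so $n\le10d$. Thus the depth $D$ of the composition satisfies $D+1\le20(d+1)$. For $r$ factors, repeated halving gives $D+1\le20^{\lceil\log r\rceil}(d+1)$, which proves (i).

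For (ii), take a copy $Z$ of $\sigma_{2n}$ in the union. One of the relations contains a set $A$ of at least $4^n/k$ of its points. Apply Lemma~\ref{lem:three} with $<_2$ equal to $<_3$, so that $a\le d$ and $b\le1$. We get $(4/3)^n\le k4^{d+1}$, and so $2n+1\le10d+11+5\log k$.
\end{proof}

\subsection{Transductions}

Let $\PP$ be a partition of an ordered graph $G$ into intervals. The \emph{quotient} $G/\PP$ is the ordered graph on $\PP$ in which distinct parts are adjacent if an edge joins them. Its depth is at most that of $G$. By Theorem~\ref{thm:MT}, for every $d$ there is an integer $c_d\ge1$ such that
\begin{equation}\label{eq:MT}
\text{if $G$ has depth at most $d$, then the degrees in $G/\PP$ sum to at most $c_d|\PP|$.}
\end{equation}
The next lemma uses the greedy merging argument of Guillemot and Marx~\cite{GM}.

\begin{lemma}\label{lem:refine}
Let $M$ be an ordered graph of depth at most $d$ and maximum degree at most $1$. Every partition $\PP$ of $M$ into intervals has a refinement $\Q$ into at most $2|\PP|$ intervals such that $M/\Q$ has maximum degree at most $4c_d$.
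\end{lemma}
\begin{proof}
The partition into singletons satisfies the degree bound. Among the refinements into intervals that do, choose $\Q$ with the fewest parts. There are at least $(|\Q|-|\PP|)/2$ disjoint pairs of consecutive parts lying in a common part of $\PP$. Merging such a pair does not increase the degree of any other part. By minimality, the two degrees in each pair therefore sum to more than $4c_d$. Now~\eqref{eq:MT} gives $2c_d(|\Q|-|\PP|)\le c_d|\Q|$.
\end{proof}

For an ordered graph $G$, define an ordered graph $M(G)$ as follows. Right after each vertex $v$, insert new vertices $(v,w)$ for the neighbors $w$ of $v$, sorted by $w$. Delete the old edges and join each $(v,w)$ to $(w,v)$. Then $M(G)$ has maximum degree at most $1$, and a fixed transduction recovers $G$ and its order from $M(G)$.

\begin{lemma}\label{lem:halfedges}
The depth of $M(G)$ is bounded in terms of the depth of $G$.
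\end{lemma}
\begin{proof}
Project each point $((v,w),(w,v))$ of the adjacency relation of $M(G)$ to $(v,w)$. This is weakly increasing in each coordinate. Two points whose projections share a coordinate are in increasing position. So the three points of a copy of $321$ have projections that differ in both coordinates. Consequently, in a copy of $\sigma_d[321]$, the middle points of the triples project to a copy of $\sigma_d$. Since $\sigma_d[321]$ is separable, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
By Lemma~\ref{lem:halfedges}, it suffices to consider a $K_{t,t}$-free graph $H\in\T(M)$, where $\T$ is fixed and $M$ is an ordered graph of depth at most $d$ and maximum degree at most $1$. Give $H$ the order inherited from $M$. Let $\psi$ be the formula of $\T$, and let $r$ be given by Theorem~\ref{thm:gaifman} for its quantifier rank.

In an ordered graph of depth at most $d$ and maximum degree at most $4c_d$, the edges split into $8c_d$ matchings. So the relation ``distance at most $r$'' is a bounded union of bounded compositions of partial injections of bounded depth. By Corollary~\ref{cor:product} it avoids $\sigma_e$, for some $e$ depending only on $d$ and $r$. Put $n=2^e$.

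Introduce unary predicates $Q_1,\dots,Q_{4n}$ and a binary symbol $<'$. Let $\psi'$ be obtained from $\psi$ by replacing each atom $x<y$ with
\[
x<'y\ \vee\ \bigvee_{i<j}\bigl(Q_i(x)\wedge Q_j(y)\bigr).
\]
This preserves the quantifier rank. Let $N$ be given by Theorem~\ref{thm:gaifman} for $\psi'$, and let $\iota$ be the increasing permutation of length $K=(4nN)^2t$. We claim that $H$ avoids the separable permutation $\sigma_e[\iota]$. By Lemma~\ref{lem:separated}, this proves the theorem.

Suppose not. Then $V(M)$ has a partition into intervals $I_1<\dots<I_n<J_1<\dots<J_n$ such that $H$ has a matching of size $K$ between $I_i$ and $J_{\sigma_e(i)}$ for each $i$. Lemma~\ref{lem:refine} refines it to a partition $\Q$ with at most $4n$ parts. In the colored graph $M$, mark the parts in order by $Q_1,Q_2,\dots$, and replace $<$ by its restriction $<'$ to pairs within one part. In the resulting structure $M'$, the formula $\psi'$ defines the adjacency of $H$. Distances in the Gaifman graph of $M'$ are at least the corresponding distances in $M/\Q$.

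Color $M'$ as in Theorem~\ref{thm:gaifman}. For each $i$, some $t$ edges of the $i$-th matching join the same two parts $A_i\subseteq I_i$ and $B_i\subseteq J_{\sigma_e(i)}$, with the same pair of colors. If $A_i$ and $B_i$ were at distance more than $r$ in $M/\Q$, the ends of these edges would span $K_{t,t}$. So the relation ``distance at most $r$'' of $M/\Q$ contains $\sigma_e$, a contradiction.
\end{proof}

\section{Reduction to stack layouts}\label{sec:stacks}

In this section we prove Theorems~\ref{thm:char} and~\ref{thm:sorting}. We cut a permutation along a staircase, turn the pieces into ordered matchings, and split these into simpler permutations. Related splittings were used by Claesson, Jel\'inek and Steingr\'imsson~\cite{CJS}, and by Jel\'inek and Valtr~\cite{JV}, who also pass to matchings.

\subsection{Passes}

A \emph{pass} transforms an order $<$ into an order $<'$ if the elements can be pushed onto a stack in the order $<$ and popped in the order $<'$, with pushes and pops interleaved. The \emph{cost} of $(<,<')$ is the least number of passes that transform $<$ into $<'$. This is the number of stacks in series needed to sort this permutation.

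One pass can keep an order or reverse it. A direct sum of permutations of cost at most $k$ has cost at most $k$. Running a pass from $<$ to $<'$ backwards in time gives a pass from the reverse of $<'$ to the reverse of $<$. Hence inverting a permutation increases its cost by at most $2$.

A partition of an ordered set is \emph{non-crossing} if there are no $x<y<x'<y'$ with $x,x'$ in one block and $y,y'$ in another.

\begin{lemma}\label{lem:blocks}
Let the ground set of $(<,<')$ be partitioned into blocks, each inducing a permutation of cost at most $k$. Then $(<,<')$ has cost at most $k+6$ in each of the following cases:
\begin{enumerate}[(i)]
\item there are two blocks;
\item each block occupies the same set of positions in both orders, and the partition is non-crossing.
\end{enumerate}
\end{lemma}
\begin{proof}
One pass turns the blocks into intervals. In case (i), pop each element of the first block at once, and hold the second block until the end. In case (ii), pop a whole block as soon as its last element is pushed; it is on top of the stack because the partition is non-crossing. A second pass restores the order within the reversed blocks.

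Doing this to $<$ and to $<'$ arranges the blocks in the same sequence. The two results thus differ by a direct sum of cost at most $k$. The total cost is at most $2+k+4$.
\end{proof}

\subsection{Properties of ordered matchings}

A \emph{component} of an ordered matching is a connected component of the graph on its edges in which crossing edges are adjacent. A set of edges is a \emph{bundle} if all its left ends precede all its right ends. The next proof adapts the pillar method of Davies and McCarty~\cite{DM} for coloring circle graphs.

\begin{lemma}\label{lem:pillars}
The edges of an ordered perfect matching of depth at most $d$ can be colored with $12c_d$ colors so that every component of every color class is a bundle.
\end{lemma}
\begin{proof}
Put $c=c_d$. A \emph{gap} is the space between two consecutive vertices, and an edge \emph{covers} the gaps between its ends. We build a list of colored gaps. The \emph{owner} of an edge is the first listed gap that it covers, if there is one, and the edge takes the color of its owner. The listed gaps cut the vertex set into \emph{segments}. For a vertex set $J$, let $O(J)$ be the set of owners of edges with an end in $J$. Starting from the empty list, we maintain two conditions:
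\begin{itemize}
\item $|O(J)|\le8c$ for every segment $J$;
\item crossing edges with different owners have different colors.
\end{itemize}

Let $J$ be a segment with at least two vertices. Scanning from the left, cut it into intervals $J_1,\dots,J_p$ with $|O(J_i)|\le4c$, and with equality for $i<p$. The gaps in $O(J)$ cut the vertices outside $J$ into at most $8c+2$ intervals. Two edges from $J$ to the same such interval cover the same gaps of $O(J)$, so they have the same owner. In the quotient by these intervals and $J_1,\dots,J_p$, each $J_i$ with $i<p$ therefore has degree at least $4c$. By~\eqref{eq:MT},
\[
4c(p-1)\le c(p+8c+2),
\]
which gives $p-1\le4c$. If $p=1$, cut $J$ into two arbitrary intervals instead.

Append the at most $4c$ new gaps to the list, and give them distinct colors not used on $O(J)$. Each new segment has at most $4c$ old owners and $4c$ new ones. Every newly owned edge lies within $J$, so the other segments are unaffected. A previously owned edge that crosses a newly owned one has an end in $J$, so its owner was in $O(J)$. Thus both conditions are preserved.

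Eventually all gaps are listed. Then the edges of a monochromatic component all have the same owner, and so they form a bundle.
\end{proof}

Call a permutation $\alpha$ \emph{tame} if the permutations avoiding $\alpha$ have bounded cost. Tameness is preserved by inversion and by reversing either order. For an ordered perfect matching $M$, let $\pi(M)$ be the permutation given by the orders of its edges by left ends and by right ends.

\begin{lemma}\label{lem:matching}
Let $\alpha$ be separable and tame. Then the permutations $\pi(M)$, where $M$ is an ordered perfect matching avoiding $\alpha$, have bounded cost.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:separated}, $M$ has bounded depth. By Lemma~\ref{lem:pillars} and repeated use of Lemma~\ref{lem:blocks}(i), we may assume that every component of $M$ is a bundle. The permutation of each component then avoids $\alpha$, so it has bounded cost.

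The vertex sets of the components form a non-crossing partition. To see this, draw the edges as chords of a circle. A component $C$ lies on one side of every chord not in $C$. So every such chord, and hence every other component, has all its ends in one arc between consecutive vertices of $C$.

Within each component, rematch the left ends to the right ends so that all its edges nest. The resulting matching $M'$ has no crossings. Identify edges with their left ends. Then one pass transforms the left-end order into the right-end order of $M'$. The right-end order of $M$ is obtained from the latter by permuting each component within its own positions. On each component this is a reversal followed by a permutation of bounded cost, so Lemma~\ref{lem:blocks}(ii) applies.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:sorting}]
A pass cannot turn $x<y<z$ into $z<'x<'y$. So passes have bounded depth, and permutations of bounded cost have bounded depth by Corollary~\ref{cor:product}(i).

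For the converse, we show that every $\sigma_d$ is tame. This is clear for $\sigma_0$ and $\sigma_1=12$. Reversing one order exchanges $\oplus$ and $\ominus$. So it suffices to show that $\alpha\ominus\alpha$ is tame whenever $\alpha$ is separable and tame.

Let $\pi\subseteq[n]^2$ be a permutation avoiding $\alpha\ominus\alpha$. For $x\in[0,n]$, let $\theta(x)$ be the largest $y\in[n]$ such that $\pi$ has a copy of $\alpha$ in $[1,x]\times[y,n]$, or $0$ if there is none. Then $\theta$ is non-decreasing, and $\pi$ has no copy of $\alpha$ in either of the rectangles
\[
U_x=[1,x]\times[\theta(x)+1,n],\qquad V_x=[x+1,n]\times[1,\theta(x)-1].
\]
Split the points $(x,y)\in\pi$ into three sets: $A$, where $y>\theta(x)$; $B$, where $y<\theta(x-1)$; and the rest. The third set is increasing. By Lemma~\ref{lem:blocks}(i), it remains to bound the costs of $A$ and $B$.

Represent $(x,y)\in A$ by an edge on the real line from $\theta(x)+\frac{x}{n+1}$ to $y$. This gives an ordered matching $M$ with $\pi(M)=A$. The points of a bundle lie in $U_x$, where $x$ is their largest first coordinate. Hence $M$ avoids $\alpha$.

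Similarly, represent $(x,y)\in B$ by an edge from $y$ to $\theta(x-1)-1+\frac{x}{n+1}$. This gives $M'$ with $\pi(M')=B^{-1}$. The points of a bundle lie in $V_{x-1}$, where $x$ is their smallest first coordinate. Hence $M'$ avoids $\alpha^{-1}$. Lemma~\ref{lem:matching} now bounds both costs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
A transduction can undo a bounded subdivision, so (ii) implies (iii). A $3$-stack layout avoids $1234$, so (iii) implies (iv). Lemma~\ref{lem:separated} and Theorem~\ref{thm:closure} show that (iv) implies (i).

Assume (i), and order $G\in\D$ with bounded depth. Write each edge as $uv$ with $u<v$, and order $E(G)$ lexicographically in two ways, by $(u,v)$ and by $(v,u)$. The resulting permutation is contained in the adjacency relation of $M(G)$. By Lemma~\ref{lem:halfedges} and Theorem~\ref{thm:sorting}, passes $<_0,<_1,\dots,<_k$ lead from the first order to the second, with $k$ bounded.

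Let $Z_j$ be a copy of $E(G)$ in the reverse of the order $<_j$. Let $W_j$ be the sequence of pushes and pops of the $j$-th pass. Arrange these sets in the order
\[
V(G),\ Z_0,\ W_1,\ Z_1,\ \dots,\ W_k,\ Z_k.
\]
Replace each edge $e=uv$ by the path that visits $u$, the copy of $e$ in $Z_0$, its push and its pop in $W_1$, its copy in $Z_1$, and so on, and ends with its copy in $Z_k$ and then $v$. For each $i$, no two of the $i$-th edges of these paths cross. So we have a $(3k+2)$-stack subdivision with $3k+1$ new vertices on each edge. Theorem~\ref{thm:DW} gives (ii).
\end{proof}

\section{Automorphisms of a binary tree}\label{sec:trees}

Let $\Omega_m=\{0,1\}^m$, and let $x|_\ell$ be the prefix of length $\ell$ of a word $x$. An \emph{automorphism of height $h$} is given by a bit $\xi(w)$ for each word $w$ of length less than $h$. It is the map $\pi$ that fixes the empty word and sends $w\alpha$ to $\pi(w)\beta$, where $\beta\equiv\alpha+\xi(w)\pmod2$. It permutes $\Omega_m$ for each $m\le h$. The main ingredient of Theorem~\ref{thm:main} is the following.

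\begin{theorem}\label{thm:rigid}
Let $d$ be sufficiently large, $h=d^4$ and $k\ge h^8$. There are automorphisms $\pi_1,\dots,\pi_k$ of height $h$ such that, for every linear order on $\Omega_h$, the relation
\[
E=\{(x,\pi_i(x)) : x\in\Omega_h,\ i\in[k]\}
\]
has depth at least $d$.
\end{theorem}

If $E$ has small depth, then $(*)$ gives a scale at which $E$ is locally monotone. On the other hand, the bits at that scale look random, so they should reverse half of all pairs. The difficulty is that the order is chosen after the bits. We deal with this by fixing the bits one level at a time, as in the hybrid arguments used for pseudorandom generators~\cite{INW}. The choice of scale is in the spirit of coarse differentiation~\cite{EFW}.

\subsection{Cells and tests}

Let $P=[2^h]$. For $s\in[0,h]$, cut $P$ into $2^s$ equal \emph{$s$-intervals}. An \emph{$s$-cell} is a product of two $s$-intervals. We need a version of Theorem~\ref{thm:MT} with a good dependence on $d$.

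\begin{lemma}\label{lem:count}
If $d\ge1$, $s\le h$, and $R\subseteq[2^s]^2$ has depth less than $d$, then $|R|\le(4h)^d2^s$.
\end{lemma}
\begin{proof}
For $d=1$, each diagonal has at most one point of $R$, so $|R|\le2\cdot2^s$. For the induction step, we may assume that $R$ has depth exactly $d\ge1$. For each $j\le s$, cut $[2^s]^2$ into $4^j$ equal squares. Call a square \emph{full} if $R$ has depth $d$ in it. By $(*)$, either every diagonal or every antidiagonal of squares has at most one full square. So at most $2\cdot2^j$ squares of level $j$ are full.

The whole square is full and the unit squares are not. Thus each point lies in a non-full quarter of a full square. By induction,
\[
|R|\le\sum_{j<s}2\cdot2^j\cdot4\cdot(4h)^d2^{s-j-1}\le(4h)^{d+1}2^s.\qedhere
\]
\end{proof}

A \emph{test of order $\ell$} is a condition on an ordered pair of points of $P^2$, of one of the following two kinds. Here $s\le t\le h$, and each of $R,R^+,R^-$ is a set of at most $2^\ell$ $s$-cells.
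\begin{itemize}
\item $T(R)$: the first point lies in a cell of $R$.
\item $T_t(R^+,R^-)$: the points lie in a common cell of $R^+$ and their $t$-cells are in increasing position, or they lie in a common cell of $R^-$ and their $t$-cells are in decreasing position.
\end{itemize}
A test of order $\ell$ is also of order $\ell+1$. For $h\ge40$, the number of tests of order $\ell$ is at most $2(h+1)^2(4^h+1)^{2\cdot2^\ell}\le2^{7h2^\ell}$.

Given $\pi_1,\dots,\pi_k$, let $\pi^{(\ell)}$ be the following random automorphism. Choose $i\in[k]$ uniformly, keep the bits of $\pi_i$ at words of length less than $\ell$, and choose all other bits independently and uniformly. Thus $\pi^{(m)}$ acts on $\Omega_m$ as a random $\pi_i$.

For $j<m$, a \emph{$j$-fork} in $\Omega_m$ is an ordered pair of words whose longest common prefix has length exactly $j$. Automorphisms permute the $j$-forks. Given a test $T$ and maps $f,f',g,g':\Omega_m\to P$, let $\Phi_\ell$ be the probability that the pair
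\[
\bigl(f(a),\,g(\pi^{(\ell)}(a))\bigr),\quad\bigl(f'(a'),\,g'(\pi^{(\ell)}(a'))\bigr)
\]
satisfies $T$, where $(a,a')$ is a uniform $j$-fork in $\Omega_m$ independent of $\pi^{(\ell)}$.

\begin{lemma}\label{lem:mixing}
Let $h\ge40$ and $k\ge h^8$. There are $\pi_1,\dots,\pi_k$ such that
\[
|\Phi_m-\Phi_\ell|\le(m-\ell)h^{-3}
\]
for all $0\le j\le\ell<m\le h$, all tests of order $\ell$, and all maps $f,f',g,g':\Omega_m\to P$.
\end{lemma}
\begin{proof}
We use induction on $m$. Suppose that the bits at words of length less than $m-1$ have been fixed. Choose the $k2^{m-1}$ bits at words of length $m-1$ independently and uniformly.

First let $\ell=m-1$, and fix $j$, the test and the maps. The expectation of $\Phi_m$ over the new bits is $\Phi_{m-1}$. The bit of $\pi_i$ at $w$ matters only if the index $i$ is chosen and $w$ is a prefix of $a$ or $a'$. So it changes $\Phi_m$ by at most $2/(k2^{m-1})$. By McDiarmid's inequality, $|\Phi_m-\Phi_{m-1}|>h^{-3}$ has probability at most
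\[
2\exp(-h^{-6}k2^m/4)\le2\exp(-10h2^m).
\]
There are at most $h\cdot2^{7h2^{m-1}}\cdot2^{4h2^m}\le2^{8h2^m}$ choices of $j$, the test and the maps. Hence we can fix the new bits so that the claim holds whenever $\ell=m-1$.

Now let $\ell<m-1$. Deleting the last letters of $a$ and $a'$ gives a uniform $j$-fork in $\Omega_{m-1}$; in particular, it gives two distinct words. So under both $\pi^{(m-1)}$ and $\pi^{(\ell)}$, the last letters of $a$, $a'$ and their two images are four independent uniform bits, independent of the four shortened words. Conditioning on these bits turns $f,f',g,g'$ into maps on $\Omega_{m-1}$. Induction gives $|\Phi_{m-1}-\Phi_\ell|\le(m-1-\ell)h^{-3}$, and the claim follows from the previous case.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Take the automorphisms from Lemma~\ref{lem:mixing}. Suppose that $\ad(E)<d$ for some order on $\Omega_h$, and use this order to identify $\Omega_h$ with $P$. Put
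\[
L=\lceil d\log(4h)\rceil,\qquad W=10^7L^2.
\]
Since $h=d^4$ and $d$ is large, $100dW\le h$.

A cell $C$ is \emph{occupied} if it meets $E$, and its \emph{rank} is $\ad(E\cap C)$. The occupied $s$-cells form a relation of depth less than $d$ in $[2^s]^2$. By Lemma~\ref{lem:count}, there are at most $2^{s+L}$ of them, for every $s$.

Throughout, $x\in\Omega_h$ and $i\in[k]$ are uniform and independent. Apply Lemma~\ref{lem:mixing} with $m=h$, $j=0$, the test $T(R)$, and all four maps equal to the identification. We obtain the following.
\begin{quote}
$(**)$ If $\ell<h$ and $R$ is a set of at most $2^\ell$ cells of equal size, then the probabilities that $(x,\pi_i(x))$ and $(x,\pi^{(\ell)}(x))$ lie in a cell of $R$ differ by at most $h^{-2}$.
\end{quote}
The word $\pi^{(\ell)}(x)$ consists of $\pi_i(x|_\ell)$ followed by fresh uniform bits. So it is uniform, and it is conditionally independent of $x$ given $x|_\ell$.

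\medskip\noindent\emph{Step 1: a range of scales with constant rank.}
For a point of $E$, consider the ranks of its $0$-cell, $W$-cell, \dots, $100dW$-cell. They form a non-increasing sequence in $[0,d-1]$, which drops fewer than $d$ times. So there is $s\le h-W$ such that, with probability at least $0.99$, the $s$-cell and the $(s+W)$-cell of $(x,\pi_i(x))$ have equal rank. Fix this $s$, and let $I(x)$ be the $s$-interval containing $x$.

\medskip\noindent\emph{Step 2: a range of letters that says little about $I(x)$.}
Let $y=\pi^{(s+L)}(x)$. By $(**)$, the $s$-cell of $(x,y)$ is occupied with probability at least $1-h^{-2}$. Hence
\[
\HH(I(x),I(y))\le1+(s+L)+2sh^{-2}\le s+2L.
\]
Since $\HH(I(y))=s$, conditional independence gives
\begin{equation}\label{eq:entropy}
\HH\bigl(I(x)\bigm|x|_{s+L}\bigr)=\HH\bigl(I(x)\bigm|x|_{s+L},\,y\bigr)\le\HH\bigl(I(x)\bigm|I(y)\bigr)\le2L.
\end{equation}
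The quantity $\HH(I(x)\mid x|_\ell)$ is non-negative and non-increasing in $\ell$. Starting at $s+L$, take $2\cdot10^4L$ consecutive steps of length $202L$. In one of them it drops by at most $10^{-4}$. Let this step go from $\ell$ to $m=\ell+202L$, and put $t=m-L$. Then
\[
s+L\le\ell<t<m<s+W.
\]
For a word $w$, let $\nu_w$ be the distribution of $I(x)$ given that $x$ extends $w$. The drop equals the mean of $D(\nu_a\|\nu_{a|_\ell})$ over $a\in\Omega_m$. By Pinsker's inequality and concavity of the square root,
\begin{equation}\label{eq:TV}
\mathbb{E}_{a\in\Omega_m}\,d_{TV}(\nu_a,\nu_{a|_\ell})\le0.01.
\end{equation}

\medskip\noindent\emph{Step 3: representatives.}
Define a random map $f:\Omega_m\to P$ as follows. For each $w\in\Omega_\ell$, draw an $s$-interval $J(w)$ from $\nu_w$. Then, independently for each $a\in\Omega_m$, let $f(a)$ be a uniform element of $J(a|_\ell)$ that extends $a$. If there is none, take the first element of $J(a|_\ell)$. Had we drawn the interval from $\nu_a$, we would have obtained a uniform extension of $a$. So the law of $f(a)$ is within $d_{TV}(\nu_a,\nu_{a|_\ell})$ of the law of a uniform extension.

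Let $g$ be an independent copy of $f$. Independently of $f$, $g$ and $i$, take a uniform $\ell$-fork $(a,a')$ in $\Omega_m$, and put
\[
(p,q)=\bigl(f(a),g(\pi_i(a))\bigr),\qquad(p',q')=\bigl(f(a'),g(\pi_i(a'))\bigr).
\]
These two points always lie in a common $s$-cell.

Call a $t$-cell \emph{good} if it is occupied and has the same rank as the $s$-cell containing it. There are at most $2^{t+L}=2^m$ good cells. By Step~1 and $(**)$, the point $(x,\pi^{(m)}(x))$ lies in a good cell with probability at least $0.99-h^{-2}$. This point has the law of a pair of independent uniform extensions of $a$ and $\pi_i(a)$. Both $a$ and $\pi_i(a)$ are uniform in $\Omega_m$, so by~\eqref{eq:TV} this law is within $0.02$ of the law of $(p,q)$. The same holds for $(p',q')$. Therefore
\begin{equation}\label{eq:good}
\Pr[\text{both $(p,q)$ and $(p',q')$ lie in good cells}]\ge0.92.
\end{equation}

\medskip\noindent\emph{Step 4: the two points are not too close.}
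Call a pair $(b,J)$, where $b\in\Omega_m$ and $J$ is an $s$-interval, \emph{light} if $\nu_b(J)<2^{-200L}$. By~\eqref{eq:entropy}, the mean of $-\log\nu_{x|_m}(I(x))$ is at most $2L$. By Markov's inequality, $(x|_m,I(x))$ is light with probability at most $0.01$. By~\eqref{eq:TV}, $(a',J(a'|_\ell))$ is light with probability at most $0.02$.

Condition on $a$, $J(a|_\ell)$ and $p$. Then $a'$ is uniform among $2^{m-\ell-1}$ words. If $(a',J(a'|_\ell))$ is not light, then $p'$ is uniform among at least $2^{h-m-200L}$ extensions of $a'$. So for each $z\in P$, the probability that the pair is not light and $p'=z$ is at most $2^{\ell+1+200L-h}$. Summing over the $2^{h-t}$ elements of the $t$-interval of $p$ gives $2^{1-L}\le0.01$.

Thus $p$ and $p'$ share a $t$-interval with probability at most $0.03$. The same holds for $q$ and $q'$, because $(\pi_i(a),\pi_i(a'))$ is also a uniform $\ell$-fork. Hence
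\begin{equation}\label{eq:apart}
\Pr[\text{the two $t$-cells are in increasing or decreasing position}]\ge0.94.
\end{equation}

\medskip\noindent\emph{Step 5: the contradiction.}
Let $R^+$ and $R^-$ be the sets of occupied $s$-cells of even and of odd rank. Since $s+L\le\ell$, both $T=T_t(R^+,R^-)$ and $T'=T_t(R^-,R^+)$ are tests of order $\ell$. By $(*)$, two points in good cells never satisfy $T$. If the events in~\eqref{eq:good} and~\eqref{eq:apart} both occur, our two points therefore satisfy $T'$. So
\[
\Pr[T]\le0.08\qquad\text{and}\qquad\Pr[T']\ge0.86.
\]
Now replace $\pi_i$ by $\pi^{(\ell)}$ in the definition of $q$ and $q'$. By Lemma~\ref{lem:mixing}, applied with $j=\ell$ to each outcome of $f'=f$ and $g'=g$, both probabilities change by at most $h^{-2}$.

After the replacement, given $a,a',i,f,g$, the image of $(a,a')$ is a uniform $\ell$-fork with common prefix $\pi_i(a|_\ell)$. Its law is invariant under exchanging the two words. This exchanges $q$ with $q'$, and hence $T$ with $T'$. So the two probabilities are now equal, a contradiction.
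\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:finish}

\begin{lemma}\label{lem:lifts}
The class $\LL$ has unbounded alternation depth. More precisely, for infinitely many $N$ it contains an $N$-vertex graph of depth at least $(\log N)^{1/4-o(1)}$.
\end{lemma}
\begin{proof}
Let $d$ be large and $h=d^4$. By Theorem~\ref{thm:MSS}, there is a connected graph $B\in\LL$ with $n$ vertices, where $2h^8\le n<4h^8$, and diameter $O(\log d)$. Fix a breadth-first spanning tree of $B$ with root $o$. It omits $k=n/2+1$ edges $u_1v_1,\dots,u_kv_k$. Let $\pi_1,\dots,\pi_k$ be given by Theorem~\ref{thm:rigid}.

For $m\le h$, define a graph $G_m$ on $V(B)\times\Omega_m$. For each $x\in\Omega_m$, it has the edge $(u,x)(v,x)$ for every tree edge $uv$, and the edge $(u_i,x)(v_i,\pi_i(x))$ for every $i$. Then $G_0=B$ and $G_{m+1}$ is a $2$-lift of $G_m$. So $G_h\in\LL$.

Consider any order on $G_h$, and let $d_0$ be its depth. Order $\Omega_h$ as the fiber $\{o\}\times\Omega_h$. Each edge of $B$, in either direction, defines a bijection between two fibers, and this bijection has depth at most $d_0$. Follow the tree from $o$ to $u_i$, then the edge $u_iv_i$, and then the tree back to $o$. This writes $\pi_i$ as a composition of $O(\log d)$ such bijections. By Corollary~\ref{cor:product}, the union of $\pi_1,\dots,\pi_k$ has depth $O((d_0+1)\log^5d)$. By Theorem~\ref{thm:rigid}, it has depth at least $d$. Thus $d_0=\Omega(d/\log^5d)$, while $\log|V(G_h)|=d^4+O(\log d)$.
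\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma$ be separable. By Lemma~\ref{lem:separated}, $\OO_\sigma$ has bounded depth. The class $\LL$ is weakly sparse, and it has unbounded depth by Lemma~\ref{lem:lifts}. By Theorem~\ref{thm:closure}, it is not transducible from $\OO_\sigma$. The first statement follows because an $s$-stack layout avoids the increasing permutation of length $s+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
For separable $\sigma$, apply Theorem~\ref{thm:main}. Suppose that $\sigma$ is not separable. Every class of bounded twin-width is transducible from the permutations avoiding some fixed $\tau$, viewed as pairs of linear orders~\cite{BNOST}. For every $\tau$ there is $k$ such that each permutation avoiding $\tau$ is a product of $k$ separable permutations~\cite{BBGT}. So it suffices to transduce such products from $\OO_\sigma$.

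Let $<_0,\dots,<_k$ be orders on a set $Z$ with each $(<_{j-1},<_j)$ separable. Concatenate copies of $Z$ ordered by $<_0,\dots,<_k$, and join consecutive copies of each element by an edge. A transduction depending only on $k$ recovers $(Z,<_0,<_k)$ from this ordered graph. The edges covering any one gap form a separable permutation or a direct sum of two of them. Every copy of a permutation in an ordered graph covers a common gap, so this graph avoids $\sigma$.
\end{proof}

\end{document}
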